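\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bo}{\mathbf{o}}

\begin{document}

\title{Maximal subgroups of Garside groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Margulis--Soifer theorem for Garside groups. A finitely generated subgroup of a Garside group has a maximal subgroup of infinite index if and only if it is not virtually abelian. In that case, it has continuum many such subgroups and contains a profinitely dense free subgroup of infinite rank. The result extends to central quotients of Garside groups and to a large class of groups acting on lattices. Since Garside groups need not be linear, the proof uses a substitute for linear algebra built from greatest common divisors and least common multiples.
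\end{abstract}

\maketitle

\section{Introduction}

The maximal subgroups of a group are the point stabilisers of its primitive permutation actions. Those of finite index can be read off from the finite quotients, whereas those of infinite index are hard to find. Answering a question of Platonov, Margulis and Soifer \cite{MS} proved that a finitely generated linear group has a maximal subgroup of infinite index precisely when it is not virtually solvable. Counterparts of their theorem are known for subgroups of mapping class groups \cite{Ivanov}, for subgroups of hyperbolic groups and groups acting on trees \cite{GG}, and for acylindrically hyperbolic groups \cite{HullOsin}. Dense free subgroups of linear groups are studied further in \cite{BG}, and it is shown in \cite{GM} that $\mathrm{SL}_n(\Z)$, for $n\ge3$, has continuum many maximal subgroups of infinite index. On the other hand, every maximal subgroup of the Grigorchuk group has finite index \cite{Pervova}.

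Garside groups \cite{DP, DDGKM} are the groups whose divisibility theory resembles that of the braid groups. They include spherical Artin groups, torus knot groups and structure groups of finite non-degenerate involutive solutions of the Yang--Baxter equation. Spherical Artin groups are linear \cite{CW, Digne}, so the theorem of Margulis and Soifer applies to them. However, Haettel and Huang \cite{HH} have constructed Garside groups that are not linear. Hyperbolicity is not available in general either, since Garside groups include products of $\Z$ with certain lattices in buildings of higher rank \cite{HH}. We are not aware of an earlier result of Margulis--Soifer type that covers all Garside groups. Even the existence of free subgroups is a question raised for the wider class of Helly groups \cite{Haettel}, which contains the Garside groups by \cite{HuangOsajda}.

In this paper, we settle the problem for all Garside groups and all their finitely generated subgroups. We show that such a subgroup $H$ is either virtually abelian, or has $2^{\aleph_0}$ maximal subgroups of infinite index. A free subgroup by itself does not yield such a maximal subgroup. Following \cite{MS}, we look for one that surjects onto every finite quotient of $H$. This requires dynamical control of every coset of every subgroup of finite index.

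The ping-pong strategy is that of Tits \cite{Tits} and of Margulis and Soifer, and our limit maps imitate the quasi-projective transformations of Furstenberg \cite{Furstenberg}. Our task is to supply the objects on which these arguments operate when there is no representation. We use integer valued functions on the divisibility lattice that preserve meets as vectors, and those that preserve joins as covectors. They turn out to have a continuous pairing and a finite dimension theory, and they give rise to smaller lattices which play the roles of subspaces and quotients. No modularity of the lattice is needed.

Section \ref{sec-lattices} develops this theory and reduces an arbitrary action on a Garside lattice to a strongly irreducible one (Theorem \ref{thm-reduction}). In Section \ref{sec-maximal}, we construct dense free subgroups from strongly irreducible actions (Theorem \ref{thm-dense}). We then deduce the main results, first for groups acting on Garside lattices (Theorem \ref{thm-actions}) and then for Garside groups and their central quotients (Theorem \ref{thm-main}). We finish with some examples and a question.

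\section{Actions of groups on Garside lattices}\label{sec-lattices}

\subsection{Preliminaries on Garside groups and Garside lattices}

By a {\it Garside lattice} we mean a non-empty lattice $(L,\le)$ together with an order automorphism $x\mapsto x+1$, called the {\it shift}, satisfying the following conditions:
\begin{enumerate}[(L1)]
\item $x<x+1$ for all $x\in L$.
\item For all $x,y\in L$, there exists $n\in\Z$ with $x\le y+n$.
\item The intervals $[x,x+1]$ are finite, of uniformly bounded cardinality.
\end{enumerate}
Here $x+n$ is the image of $x$ under the $n$-th power of the shift. Such lattices appear in \cite{HH, HuangOsajda}; note that finiteness is part of our definition. The {\it height} $\hgt L\ge 1$ is the largest number of strict inequalities in a chain contained in some interval $[x,x+1]$. Groups always act by order automorphisms commuting with the shift. We write $L/\Z$ for the set of orbits of the shift.

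Let $G$ be a non-trivial Garside group, with Garside monoid $G^+$ and Garside element $\Delta$. We need only the following standard facts \cite{DP, DDGKM}:
\begin{itemize}
\item The relation $x\le y\Leftrightarrow x^{-1}y\in G^+$ is a lattice order on $G$.
\item $\Delta G^+=G^+\Delta$, and every element of $G$ is below some power of $\Delta$.
\item $\Delta$ has finitely many divisors.
\end{itemize}
Thus, $G$ is a Garside lattice with shift $x\mapsto x\Delta$, and left multiplication is a free action of $G$ on this lattice.

\begin{lemma}\label{lem-intervals}
Let $L$ be a non-empty poset with binary joins and with an automorphism satisfying (L1)--(L3). Then all intervals of $L$ are finite, and $L$ is a countable Garside lattice.
\end{lemma}

\begin{proof}
If $n\ge1$ and $y\in[x-n,x]$, then $z=y\vee(x-1)$ lies in $[x-1,x]$ and $y\in[z-(n-1),z]$. By induction, $[x-n,x]$ is finite. By (L2), all intervals are finite and $L$ is countable. Given $x$ and $y$, choose a common lower bound $c$. The common lower bounds above $c$ form a finite set, and their join is the meet of $x$ and $y$.
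\end{proof}

In particular, a non-empty subset of a Garside lattice that is closed under meets and bounded below has a least element. For $x,y\in L$, set
$$\delta(x,y)=\min\{n\in\Z\mid x\le y+n\}.$$
This is an integer by (L1) and (L2), and $\delta$ satisfies the triangle inequality. The function $\delta(x,y)+\delta(y,x)$ induces a metric on $L/\Z$, whose balls are finite by Lemma \ref{lem-intervals}.

\subsection{Vectors and covectors of Garside lattices}

Throughout this subsection, $L$ is a Garside lattice with a base point $o$. A {\it vector} is a function $v:L\to\Z$, and a {\it covector} is a function $\xi:L\to\Z$, such that for all $x,y\in L$,
\begin{align*}
v(x+1)&=v(x)+1, & v(x\wedge y)&=\min\{v(x),v(y)\},\\
\xi(x+1)&=\xi(x)+1, & \xi(x\vee y)&=\max\{\xi(x),\xi(y)\}.
\end{align*}
We denote their sets by $V(L)$ and $V^*(L)$, and give these the topology of pointwise convergence. Automorphisms act on both by $(gf)(x)=f(g^{-1}x)$.

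Every vector or covector $f$ is order preserving, and hence $f(x)-f(y)\le\delta(x,y)$. Consequently, the quotients $P(L)$ and $P^*(L)$ of $V(L)$ and $V^*(L)$ by the addition of constants are compact and metrisable. We identify them with the sets of functions vanishing at $o$.

Each $a\in L$ gives a vector $v_a(x)=-\delta(a,x)$ and a covector $\xi_a(x)=\delta(x,a)$. Define
$$\langle\xi,v\rangle=\sup_{x\in L}\,\big(v(x)-\xi(x)\big)\in\Z\cup\{\infty\}.$$
The inequality $f(x)-f(y)\le \delta(x,y)$ gives
\begin{equation}\label{eq-basic}
\langle\xi_a,v\rangle=v(a),\qquad\langle\xi,v_a\rangle=-\xi(a),\qquad v\ge v_a+v(a).
\end{equation}
We write $\xi\perp v$ if $\langle\xi,v\rangle=\infty$. The sets $\xi^\perp\subseteq V(L)$ and $v^\perp\subseteq V^*(L)$ are defined accordingly.

\begin{example}\label{ex-linear}
Let $k$ be a non-archimedean local field with valuation ring $\mathcal{O}$ and uniformiser $\varpi$. The $\mathcal{O}$-lattices in $k^n$, ordered by inclusion, form a Garside lattice with $x+1=\varpi^{-1}x$. A non-zero $e\in k^n$ gives the vector $v(x)=\max\{m\mid\varpi^{-m}e\in x\}$. A non-zero linear form $f$ gives the covector $\xi$ defined by $f(x)=\varpi^{-\xi(x)}\mathcal{O}$. Then $\langle\xi,v\rangle$ is the valuation of $f(e)$, so that $\xi\perp v$ means $f(e)=0$.
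\end{example}

The next lemma is close in spirit to the falsification by fellow traveller property, which was proved for Garside groups by Holt \cite{Holt}.

\begin{lemma}\label{lem-continuity}
The pairing $V^*(L)\times V(L)\to\Z\cup\{\infty\}$ is continuous. In particular, the relation $\perp$ is closed in $P^*(L)\times P(L)$.
\end{lemma}

\begin{proof}
We may assume that $v(o)=\xi(o)=0$, so that $\langle\xi,v\rangle\ge0$. Suppose that $\langle\xi,v\rangle\ge k\ge0$. After applying a power of the shift, we find $y$ with $\xi(y)=0$ and $v(y)\ge k$. The element $x=(o\vee y)\wedge(o+k)$ lies in $[o,o+k]$, and satisfies $\xi(x)\le0$ and $v(x)\ge k$. Thus, whether $\langle\xi,v\rangle\ge k$ is decided by the restrictions of $\xi$ and $v$ to the finite set $[o,o+k]$.
\end{proof}

For vectors $v$ and $w$, write $v\preceq w$ if $v-w$ is bounded below, and $v\sim w$ if $v-w$ is bounded. One should read $v\preceq w$ as saying that $v$ lies in the span of $w$. By \eqref{eq-basic}, we have $v\preceq v_o$ for every $v$. Set
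$$L_w=\{u\in V(L)\mid u\sim w\}.$$
We give $L_w$ the reverse of the pointwise order and the shift $u\mapsto u-1$. Joins in $L_w$ are pointwise minima. Inequalities between functions will always be meant pointwise.

\begin{lemma}\label{lem-sub}
For each vector $w$, the poset $L_w$ is a Garside lattice, and $L_{v_o}\cong L$. If $v\preceq w$ and $v\not\sim w$, then $\hgt L_v<\hgt L_w$.
\end{lemma}

\begin{proof}
The map $a\mapsto v_a$ is an order embedding $L\to L_{v_o}$ commuting with the shifts. If $u\sim v_o$, then $\{x\mid u(x)\ge0\}$ is closed under meets and bounded below. It has a least element $a$, and then $u=v_a$. Hence, $L_{v_o}\cong L$.

Conditions (L1) and (L2) are clear for every $L_v$. Suppose that $v\preceq w$ and that $L_w$ is already known to be a Garside lattice. Take $u_0\in L_v$ and a finite set $E$ of vectors $u$ with $u_0-1\le u\le u_0$. Put $z_k=\min\{w,u_0-k\}\in L_w$. The order preserving map
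$$E\to L_w,\qquad u\mapsto\min\{w,u-k\},$$
takes its values between $z_{k+1}$ and $z_k$, and $z_{k+1}\ge z_k-1$. It is injective for large $k$, because two distinct elements of $E$ differ at some point of $L$. Therefore, $L_v$ satisfies (L3), and it is a Garside lattice by Lemma \ref{lem-intervals}. Taking $w=v_o$ proves the first assertion for every vector.

If moreover $v\not\sim w$, then $u_0-w$ is unbounded above. For each $k$, there is thus a point at which $z_{k+1}=z_k=w$, and so $z_{k+1}\ne z_k-1$. If $E$ is a chain, then its image can be extended by $z_k-1$. This gives the strict inequality of heights.
\end{proof}

A {\it subspace} is a subset $W\subseteq V(L)$ that is closed under pointwise minima and contains $v$ whenever $v\preceq w\in W$. Any intersection of subspaces is a subspace. Subspaces are invariant under the addition of constants, so we also regard them as subsets of $P(L)$. Define $\dim\emptyset=0$, and $\dim W=\max_{w\in W}\hgt L_w$ for $W\ne\emptyset$.

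\begin{lemma}\label{lem-dimension}
The following hold:
\begin{enumerate}[(1)]
\item Each non-empty subspace is of the form $\{v\mid v\preceq w\}$ for some vector $w$, which is unique up to $\sim$.
\item If $W\subsetneq W'$ are subspaces, then $\dim W<\dim W'\le\hgt L$.
\item For each covector $\xi$, the set $\xi^\perp$ is a subspace.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $w\in W$ with $\hgt L_w$ maximal. For $v\in W$, we have $w\preceq\min\{v,w\}\in W$. Lemma \ref{lem-sub} forces $\min\{v,w\}\sim w$, that is, $v\preceq w$. This proves (1), and (2) follows from (1) and Lemma \ref{lem-sub}.

For (3), it is clear that $v\preceq w\in\xi^\perp$ implies $v\in\xi^\perp$. Let $v,v'\in\xi^\perp$ and $k\in\Z$. Choose $x,x'$ with $\xi(x)=\xi(x')=0$ and $v(x),v'(x')\ge k$. At $x\vee x'$, the covector $\xi$ vanishes and $\min\{v,v'\}$ is at least $k$. Hence, $\min\{v,v'\}\in\xi^\perp$.
\end{proof}

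\begin{remark}\label{rmk-duality}
Reversing the order and inverting the shift turns $L$ into another Garside lattice of the same height. Its vectors are the negatives of the covectors of $L$, and vice versa, and the pairing is unchanged. Thus, we also have subspaces of $V^*(L)$, they satisfy Lemma \ref{lem-dimension}(2), and each $v^\perp$ is one of them.
\end{remark}

Next, we construct quotients. Fix a vector $w$. For $x\in L$ and $k\in\Z$, let $x[k]$ be the least element of $\{y\ge x\mid w(y)\ge k\}$. This element is non-decreasing in $x$ and in $k$, and
$$(x+1)[k]=x[k-1]+1.$$
Write $x\sqsubseteq y$ if $x\le y[k]$ for some $k$. Equivalently, $x[k]\le y[k]$ for all large $k$. This is a shift invariant preorder, and it depends only on the $\sim$-class of $w$. Let $L/w$ be the associated poset.

\begin{lemma}\label{lem-quotient}
Either $L/w$ is a single point, or it is a Garside lattice with $\hgt(L/w)<\hgt L$.
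\end{lemma}

\begin{proof}
The class of $x\vee y$ is the join of the classes of $x$ and $y$, and (L2) is inherited from $L$. If $x+1\sqsubseteq x$ for some $x$, then all the elements $x+n$ are equivalent, and $L/w$ is a point by (L2). Otherwise, (L1) holds.

Let $y_1,\ldots,y_m$ be pairwise inequivalent elements with $x\sqsubseteq y_i\sqsubseteq x+1$. Each $y_i[k]$ is equivalent to $y_i$. For large $k$, the map $y_i\mapsto y_i[k]$ is therefore injective, carries $\sqsubseteq$ to $\le$, and satisfies
$$x[k-1]\le x[k]\le y_i[k]\le x[k-1]+1.$$
This proves (L3), and Lemma \ref{lem-intervals} applies. For $k>w(x)$, we have $x[k-1]\le x+(k-1-w(x))$, so that $w(x[k-1])=k-1$. Hence, $x[k-1]<x[k]$. If the $y_i$ form a chain, then its image can be extended by $x[k-1]$, and the height drops.
\end{proof}

\subsection{Reduction to strongly irreducible actions}

We call an action of a group $H$ on a Garside lattice $L$
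\begin{itemize}
\item {\it unbounded} if all orbits of $H$ in $L/\Z$ are infinite;
\item {\it strongly irreducible} if there is no triple consisting of a subgroup $H'$ of finite index, a vector $v$ and a covector $\xi$ such that $H'v\subseteq\xi^\perp$.
\end{itemize}
The conditions $H'v\subseteq\xi^\perp$ and $H'\xi\subseteq v^\perp$ are equivalent. Both properties pass to subgroups of finite index.

\begin{theorem}\label{thm-reduction}
Let a group $H$ act on a Garside lattice $L$. Then at least one of the following holds:
\begin{enumerate}[(a)]
\item There are a subgroup $H'$ of finite index and a homomorphism $\chi:H'\to\Z^d$ such that each finitely generated subgroup of $\ker\chi$ fixes a point of $L$.
\item Some subgroup of finite index in $H$ has an unbounded strongly irreducible action on some Garside lattice.
\end{enumerate}
\end{theorem}

\begin{proof}
We use induction on $\hgt L$. If the class of some $x$ in $L/\Z$ has a finite orbit, then (a) holds with $H'$ the stabiliser of this class and $\chi$ defined by $hx=x+\chi(h)$. So, we may assume that the action is unbounded and that (b) fails.

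There are then $H_1$ of finite index, $v$ and $\xi$ with $H_1v\subseteq\xi^\perp$. The subspace
$$W=\bigcap_{h\in H_1}(h\xi)^\perp$$
is non-empty and $H_1$-invariant. It does not contain $v_o$, by \eqref{eq-basic}. Write $W=\{u\mid u\preceq w\}$. Then $w\not\sim v_o$, and the $\sim$-class of $w$ is $H_1$-invariant. Hence, $H_1$ acts on $L_w$ and on $L/w$. By Lemmas \ref{lem-sub} and \ref{lem-quotient}, each of these is a Garside lattice of smaller height or, in the case of $L/w$, possibly a point.

Apply the induction hypothesis to both actions, intersect the resulting subgroups, and take the product of the resulting homomorphisms. We obtain $H'$ and $\chi$ such that each finitely generated subgroup $N\le\ker\chi$ fixes a vector $w'\sim w$ and the class in $L/w$ of some $x\in L$. Form the elements $x[k]$ using $w'$. For each generator $s$ of $N$ and all large $k$, we have
$$s(x[k])=(sx)[k]=x[k].$$
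The first equality holds since $sw'=w'$, and the second since $sx$ and $x$ are equivalent. Thus, $N$ fixes $x[k]$ for large $k$, and (a) holds.
\end{proof}

\section{Maximal subgroups of Garside groups}\label{sec-maximal}

A subgroup $F$ of a group $H$ is {\it profinitely dense} if it meets every coset of every normal subgroup of finite index. We say that $H$ has {\it property} (D) if, for each sequence $M_1,M_2,\ldots$ of proper subgroups, $H$ contains a profinitely dense free subgroup of infinite rank which is contained in no $M_i$.

\subsection{Dense free subgroups}

\begin{theorem}\label{thm-dense}
Let $H$ be a finitely generated group. If a subgroup $H_1$ of finite index has an unbounded strongly irreducible action on a Garside lattice $L$, then $H$ has property {\rm(D)}.
\end{theorem}

The proof occupies the rest of this subsection and rests on four lemmas. The elements outside $H_1$ do not act on $L$, so we first induce the action. The group $H$ acts on
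$$H\times_{H_1}L=L_1\sqcup\cdots\sqcup L_r,$$
permuting these copies of $L$ by isomorphisms. The normal core $H_0$ of $H_1$ preserves each $L_j$, and its action there is unbounded and strongly irreducible. Choose base points $o_j\in L_j$, and set the following notation:
\begin{itemize}
\item $\bP=\prod_jP(L_j)$ and $\bP^*=\prod_jP^*(L_j)$. These are compact metrisable spaces on which $H$ acts by homeomorphisms.
\item $\bo=(v_{o_1},\ldots,v_{o_r})\in\bP$, and $\Lambda$ is the closure of the orbit $H\bo$.
\item $K(\eta)=\{y\in\bP\mid\eta_j\perp y_j\text{ for some }j\}$ for $\eta\in\bP^*$.
\end{itemize}
Each $K(\eta)$ is closed, and $hK(\eta)=K(h\eta)$. We say that $y$ is {\it transverse} to $\eta$ if $y\notin K(\eta)$. By \eqref{eq-basic}, the point $\bo$ is transverse to every $\eta$.

\begin{lemma}\label{lem-transverse}
Let $(y^1,\eta^1),\ldots,(y^m,\eta^m)\in\bP\times\bP^*$, let $N$ be a subgroup of finite index in $H$, and let $c\in H$. Then there exists $h\in cN$ such that both $hy^i$ and $h^{-1}y^i$ are transverse to $\eta^i$ for every $i$.
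\end{lemma}

\begin{proof}
We may assume that $N\le H_0$. Write $h=cg$ with $g\in N$. We need $gy^i$ to be transverse to $c^{-1}\eta^i$, and $c^{-1}y^i$ to be transverse to $g\eta^i$. In coordinates, these are finitely many conditions of the form
$$gp_s\notin q_s^\perp.$$
Here $p_s$ lies in a space $X_s$, which is one of the $P(L_j)$ or $P^*(L_j)$, and $q_s$ lies in the corresponding dual space.

Call a subset of $X=\prod_sX_s$ a {\it box} if it is a product of subspaces. Boxes are closed under intersection. By Lemma \ref{lem-dimension} and Remark \ref{rmk-duality}, they satisfy the descending chain condition. By K\"onig's lemma, so do finite unions of boxes. These unions are thus the closed sets of a Noetherian topology on $X$, which is preserved by $N$.

The orbit of $p=(p_s)$ under $N$ has finitely many irreducible components in this topology. Let $C$ be one containing $p$. Its stabiliser $N'$ has finite index in $N$. If no $g$ satisfies all the conditions, then $C$ is covered by the finitely many boxes $\{x\in X\mid x_s\in q_s^\perp\}$, and hence lies in one of them. For this $s$, we get $N'p_s\subseteq q_s^\perp$, contrary to strong irreducibility.
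\end{proof}

\begin{lemma}\label{lem-limit}
Each sequence in $H$ has a subsequence $(g_n)$ for which there exist $\eta\in\bP^*$ and a map $\pi:\bP\setminus K(\eta)\to\bP$ with the following properties:
\begin{enumerate}[(1)]
\item If $y_n\to y$ and $y\notin K(\eta)$, then $g_ny_n\to\pi(y)$.
\item $\pi(y)_j^\perp\supseteq\pi(\bo)_j^\perp$ for all $y\notin K(\eta)$ and all $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that all $g_n$ induce the same permutation of the $L_j$, and then treat one factor at a time. So, consider isomorphisms $g_n:L_i\to L_j$, and put $c_n=\xi_{g_n^{-1}o_j}(o_i)$. For $x\in L_j$, the triangle inequality gives
$$-\delta(x,o_j)\le\xi_{g_n^{-1}x}-\xi_{g_n^{-1}o_j}\le\delta(o_j,x).$$
By compactness and a diagonal argument, we may assume that $\xi_{g_n^{-1}x}-c_n$ converges to a covector $\theta_x$ of $L_i$ for every $x\in L_j$. Each difference $\theta_x-\theta_{o_j}$ is bounded. Let $\eta_i$ be the class of $\theta_{o_j}$.

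If $v_n\to v$ in $V(L_i)$, then \eqref{eq-basic} and Lemma \ref{lem-continuity} give
$$(g_nv_n)(x)+c_n=\langle\xi_{g_n^{-1}x}-c_n,\,v_n\rangle\longrightarrow\langle\theta_x,v\rangle.$$
When $v\notin\eta_i^\perp$, the limit is finite for every $x$. It then defines a vector $\pi(v)$ of $L_j$, which proves (1). Further, $v\ge v_{o_i}+v(o_i)$ implies $\pi(v)\ge\pi(v_{o_i})+v(o_i)$. Any covector that is orthogonal to $\pi(v_{o_i})$ is therefore orthogonal to $\pi(v)$, which proves (2).
\end{proof}

A limit map need not be constant for any choice of sequence. The next lemma provides a compact set that behaves like a single attracting point, as far as transversality is concerned.

\begin{lemma}\label{lem-contracting}
There exist a non-empty compact set $A\subseteq\Lambda\setminus\{\bo\}$, points $\eta^+,\eta^-\in\bP^*$ and a sequence $(u_n)$ in $H$ such that the following hold, where $K=\Lambda\cap\big(K(\eta^+)\cup K(\eta^-)\big)$:
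\begin{enumerate}[(1)]
\item If one point of $A$ is transverse to some $\eta\in\bP^*$, then all points of $A$ are.
\item For each compact $C\subseteq\Lambda\setminus K$ and each neighbourhood $U$ of $A$ in $\Lambda$, we have $u_nC\subseteq U$ and $u_n^{-1}C\subseteq U$ for all large $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\rho(y)=\sum_j\dim y_j^\perp$ on $\Lambda$ is bounded and integer valued, and $\rho(\bo)=0$. We claim that it is not identically zero. Choose $h_n\in H_0$ such that the points $a_n=h_no_1$ leave every finite subset of $L_1/\Z$. Then
$$\big\langle\xi_{a_n}-\xi_{a_n}(o_1),\;v_{a_n}-v_{a_n}(o_1)\big\rangle=\delta(o_1,a_n)+\delta(a_n,o_1)\longrightarrow\infty.$$
By Lemma \ref{lem-continuity}, any limit point $y$ of $(h_n\bo)$ has $y_1^\perp\ne\emptyset$. This proves the claim.

Choose $z\in\Lambda$ at which $\rho$ is maximal, and set
$$A=\{y\in\Lambda\mid y_j^\perp\supseteq z_j^\perp\text{ for all }j\}.$$
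This set is closed, and it contains $z$ but not $\bo$. By maximality and Remark \ref{rmk-duality}, we have $y_j^\perp=z_j^\perp$ for all $y\in A$ and all $j$. This proves (1). Lemma \ref{lem-limit}(2) shows that
\begin{equation}\label{eq-into-A}
\pi\big(\Lambda\setminus K(\eta)\big)\subseteq A\quad\text{for every limit map $\pi$ with $\pi(\bo)\in A$.}
\end{equation}

Take $g_n\in H$ with $g_n\bo\to z$. Passing to a subsequence, we may assume that $(g_n)$ has a limit map $\pi$, defined off $K(\zeta)$ for some $\zeta\in\bP^*$, and that $g_n^{-1}\bo$ converges to some $z'\in\Lambda$. By Lemma \ref{lem-transverse}, there is $h\in H$ such that $hz'$ and $h^{-1}z'$ are transverse to $\zeta$. Put $u_n=g_nhg_n^{-1}$. Then
$$u_n^{\pm1}\bo=g_n\big(h^{\pm1}g_n^{-1}\bo\big)\longrightarrow\pi(h^{\pm1}z')\in A.$$
Pass to a further subsequence along which $(u_n)$ and $(u_n^{-1})$ have limit maps, defined off $K(\eta^+)$ and $K(\eta^-)$, respectively. By \eqref{eq-into-A}, both limit maps send $\Lambda\setminus K$ into $A$. Now (2) follows from Lemma \ref{lem-limit}(1) and the compactness of $C$.
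\end{proof}

We fix $A$, $K$ and $(u_n)$ as above, and use the following terms:
\begin{itemize}
\item Elements $h,h'\in H$ are {\it independent} if $hA\cap h'K=\emptyset$ and $h'A\cap hK=\emptyset$.
\item For $B\subseteq\Lambda$ compact and $O\subseteq\Lambda$ open, an element $h\in H$ is {\it adapted} to $(B,O)$ if $hA\subseteq O$ and $B\cap hK=\emptyset$.
\end{itemize}
Independence is preserved when both elements are multiplied on the left by the same element of $H$.

\begin{remark}\label{rmk-independent}
Fix $z\in A$. By Lemma \ref{lem-contracting}(1), the elements $k$ and $h$ are independent if and only if $kz$ is transverse to $h\eta^\pm$ and $k^{-1}(hz)$ is transverse to $\eta^\pm$, for both signs. By Lemma \ref{lem-transverse}, every coset of a subgroup of finite index therefore contains an element that is independent of each member of a given finite subset of $H$.
\end{remark}

\begin{lemma}\label{lem-step}
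Suppose that some $p\in H$ is adapted to $(B,O)$. Let $X\subseteq H$ be either a coset of a normal subgroup of finite index, or the complement of a proper subgroup. Then there exist pairwise independent elements $h,h',p'$, all adapted to $(B,O)$, such that $hu_nh'^{-1}\in X$ for infinitely many $n$.
\end{lemma}

\begin{proof}
Put $t_m=pu_m$. We first observe that if $k$ is independent of $1$, then $t_mk$ is adapted to $(B,O)$ for all large $m$. Indeed, $kA$ and $p^{-1}B$ are compact subsets of $\Lambda\setminus K$, while $p^{-1}O$ and $\Lambda\setminus kK$ are neighbourhoods of $A$. By Lemma \ref{lem-contracting}(2), for large $m$,
$$u_mkA\subseteq p^{-1}O\quad\text{and}\quad u_m^{-1}p^{-1}B\subseteq\Lambda\setminus kK,$$
as required. Now choose $k',k''$ such that $1,k',k''$ are pairwise independent. We shall take $h'=t_mk'$ and $p'=t_mk''$ for a suitable large $m$. There are two cases.

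\begin{enumerate}[(1)]
\item $X=cN$, with $N$ normal of finite index. There are $u\in H$ and an infinite set $I$ of indices such that $u_nN=uN$ for all $n\in I$. The condition
$$(pu)\,k\,u\,k'^{-1}(pu)^{-1}\in cN$$
prescribes the coset of $k$ modulo $N$. By Remark \ref{rmk-independent}, choose $k$ in that coset and independent of $1,k',k''$. Take $m\in I$ large and $h=t_mk$. Then $hu_nh'^{-1}\in X$ for all $n\in I$.

\item $X=H\setminus M$, with $M$ a proper subgroup. Let $S$ be a finite generating set of $H$ containing $1$. Choose $k$ independent of $s^{-1}$, $s^{-1}k'$ and $s^{-1}k''$ for all $s\in S$. Then each $sk$ is independent of $1,k',k''$. Take $m$ so large that $h'$, $p'$ and all the elements $t_msk$ are adapted to $(B,O)$.

Since $t_mSt_m^{-1}$ generates $H$, there is $s\in S$ with $t_mst_m^{-1}\notin M$. For every $n$, we have
$$\big(t_msk\,u_nh'^{-1}\big)\big(t_mk\,u_nh'^{-1}\big)^{-1}=t_mst_m^{-1},$$
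so at least one of the two bracketed elements lies in $X$. Hence, one of the choices $h=t_mk$ and $h=t_msk$ works for infinitely many $n$. \qedhere
\end{enumerate}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-dense}]
Let $M_1,M_2,\ldots$ be proper subgroups. As $H$ is finitely generated, it has only countably many subgroups of finite index. Let $X_1,X_2,\ldots$ be a list of all the cosets of normal subgroups of finite index, together with all the sets $H\setminus M_i$. It suffices to find elements $a_i\in X_i$ that freely generate a free group.

Set $B_0=\{\bo\}$ and $O_0=\Lambda\setminus\{\bo\}$. The identity is adapted to $(B_0,O_0)$. Suppose that some element is adapted to $(B_{i-1},O_{i-1})$, and let $h,h',p'$ be given by Lemma \ref{lem-step} for $X=X_i$. By their independence, we can choose inside $O_{i-1}$
\begin{itemize}
\item a compact neighbourhood $C_i^+$ of $hA$, disjoint from $h'K\cup p'K$;
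\item a compact neighbourhood $C_i^-$ of $h'A$, disjoint from $hK\cup p'K$;
\item an open neighbourhood $O_i$ of $p'A$, whose closure is disjoint from $hK\cup h'K$.
\end{itemize}
Put $B_i=B_{i-1}\cup C_i^+\cup C_i^-$. Then $p'$ is adapted to $(B_i,O_i)$, so the construction continues.

The compact set $B_{i-1}\cup C_i^+\cup\overline{O_i}$ misses $h'K$, and the compact set $B_{i-1}\cup C_i^-\cup\overline{O_i}$ misses $hK$. By Lemma \ref{lem-contracting}(2), we can choose $n$ such that $a_i=hu_nh'^{-1}$ lies in $X_i$ and satisfies
$$a_i^{\pm1}\big(B_{i-1}\cup C_i^\pm\cup\overline{O_i}\big)\subseteq C_i^\pm.$$

The sets $C_j^\pm$ lie in $B_{i-1}$ for $j<i$, and in $O_i$ for $j>i$. Thus, for $\epsilon=\pm1$, the element $a_i^{\epsilon}$ maps the point $\bo$, and every set $C_j^{\epsilon'}$ other than $C_i^{-\epsilon}$, into $C_i^\epsilon$. By induction on length, a non-empty reduced word in the $a_i$ whose leftmost letter is $a_i^\epsilon$ sends $\bo$ into $C_i^\epsilon$. Since $C_i^\epsilon\subseteq O_0$ does not contain $\bo$, the word is non-trivial in $H$.
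\end{proof}

\subsection{Maximal subgroups of infinite index}

The first part of the following proof is the argument of Margulis and Soifer \cite{MS}.

\begin{lemma}\label{lem-maximal}
A finitely generated group $H$ with property {\rm(D)} has $2^{\aleph_0}$ conjugacy classes of maximal subgroups of infinite index.
\end{lemma}

\begin{proof}
A free subgroup $F$ of infinite rank is proper, because $H$ is finitely generated. For the same reason, Zorn's lemma places $F$ in a maximal subgroup $M$. If $F$ is profinitely dense, then so is $M$, and hence $M$ has infinite index. By property (D), no countable list exhausts the maximal subgroups of infinite index.

The subgroups of $H$ form a closed subset of $\{0,1\}^H$. Let $S$ be a finite generating set. A subgroup $M$ is maximal if and only if $S\not\subseteq M$ and, for each $h\in H$, either $h\in M$ or $S\subseteq\langle M,h\rangle$. These are countably many open conditions on $M$. Removing the countably many subgroups of finite index leaves an uncountable Borel set, which has cardinality $2^{\aleph_0}$ by \cite[Theorem 13.6]{Kechris}. Finally, each conjugacy class of subgroups is countable.
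\end{proof}

\begin{theorem}\label{thm-actions}
Let $H$ be a finitely generated group acting on a Garside lattice, with point stabilisers of uniformly bounded finite order. Then either $H$ is virtually abelian, or it has property {\rm(D)} and $2^{\aleph_0}$ conjugacy classes of maximal subgroups of infinite index.
\end{theorem}

\begin{proof}
Apply Theorem \ref{thm-reduction}. In case (a), the finitely generated subgroups of $\ker\chi$ have bounded order, so $\ker\chi$ is finite. Then $H'$ is finitely generated and finite-by-abelian, and hence virtually abelian. In case (b), use Theorem \ref{thm-dense} and Lemma \ref{lem-maximal}.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm-main}
Let $G$ be a Garside group, $Z$ a central subgroup of $G$ (possibly trivial), and $H$ a finitely generated subgroup of $G/Z$. Then the following statements are equivalent:
\begin{enumerate}[(1)]
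\item $H$ is not virtually abelian.
\item $H$ contains a profinitely dense free subgroup of infinite rank.
\item $H$ has a maximal subgroup of infinite index.
\item $H$ has $2^{\aleph_0}$ conjugacy classes of maximal subgroups of infinite index.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (1), and choose a finitely generated subgroup $\widetilde H\le G$ mapping onto $H$. It is not virtually abelian, and it acts freely on the Garside lattice $G$. By Theorem \ref{thm-actions}, it has property (D). Given proper subgroups $M_i$ of $H$, apply this property to their preimages in $\widetilde H$. The resulting free group has trivial centre, so it meets $Z$ trivially. Its image in $H$ is free of infinite rank, profinitely dense, and contained in no $M_i$. Thus, $H$ has property (D). This gives (2), and (4) follows from Lemma \ref{lem-maximal}.

Clearly, (2) implies (1), and (4) implies (3). To see that (3) implies (1), suppose that $T$ is a normal abelian subgroup of finite index in $H$, and let $M$ be a maximal subgroup. If $T\le M$, then $M$ has finite index. Otherwise, $MT=H$, the subgroup $M\cap T$ is normal in $H$, and $T/(M\cap T)$ has no proper non-trivial $H$-invariant subgroup. A finitely generated abelian group with no proper non-trivial characteristic subgroup is finite. So, $M$ again has finite index.
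\end{proof}

\begin{remark}
Finite generation was used in Theorem \ref{thm-dense} only to list the cosets and in case (2) of Lemma \ref{lem-step}. Taking every $X_i$ to be $H$, the same proof shows that an arbitrary subgroup of a Garside group is virtually abelian or contains a non-abelian free group.
\end{remark}

\subsection{Examples}

\begin{example}The non-linear Garside groups of \cite{HH} are not virtually abelian, since finitely generated virtually abelian groups are linear. By Theorem \ref{thm-main}, each of them has continuum many inequivalent primitive actions on infinite sets. The same is true of each of their finitely generated subgroups that is not virtually abelian.
\end{example}

\begin{example}
An isotropy group of a Garside groupoid of finite type, also called a weak Garside group of finite type, acts freely on a Garside lattice \cite{HH, HuangOsajda}. Hence, Theorem \ref{thm-actions} applies to all finitely generated subgroups of these groups.
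\end{example}

\begin{example}
Let $\mathcal{B}$ be a uniformly locally finite Euclidean building of type $\widetilde A_n$. Its vertex set has the form $L/\Z$ for a modular Garside lattice $L$, and type preserving automorphisms of $\mathcal{B}$ act on $L$ \cite{HH, Hirai}. Thus, Theorem \ref{thm-actions} applies to every finitely generated subgroup of a type preserving uniform lattice in the automorphism group of $\mathcal{B}$. This includes the exotic buildings of type $\widetilde A_2$. For these, the existence of free subgroups is already known from \cite{OP}.
\end{example}

Our proof depends on the order structure, both for the dimension theory and for the induction in Theorem \ref{thm-reduction}. It does not cover Helly groups in general, and we leave the following open.

\begin{question}
Does every finitely generated subgroup of a Helly group that is not virtually abelian have a maximal subgroup of infinite index?
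\end{question}

\begin{thebibliography}{99}

\bibitem{BG} E. Breuillard and T. Gelander, \emph{A topological Tits alternative}, Ann. of Math. (2) 166 (2007), 427--474.

\bibitem{CW} A. M. Cohen and D. B. Wales, \emph{Linearity of Artin groups of finite type}, Israel J. Math. 131 (2002), 101--123.

\bibitem{DDGKM} P. Dehornoy, F. Digne, E. Godelle, D. Krammer and J. Michel, \emph{Foundations of Garside theory}, EMS Tracts in Mathematics 22, European Mathematical Society, 2015.

\bibitem{DP} P. Dehornoy and L. Paris, \emph{Gaussian groups and Garside groups, two generalisations of Artin groups}, Proc. London Math. Soc. (3) 79 (1999), 569--604.

\bibitem{Digne} F. Digne, \emph{On the linearity of Artin braid groups}, J. Algebra 268 (2003), 39--57.

\bibitem{Furstenberg} H. Furstenberg, \emph{Boundary theory and stochastic processes on homogeneous spaces}, Proc. Sympos. Pure Math. 26, Amer. Math. Soc., 1973, 193--229.

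\bibitem{GG} T. Gelander and Y. Glasner, \emph{Countable primitive groups}, Geom. Funct. Anal. 17 (2008), 1479--1523.

\bibitem{GM} T. Gelander and C. Meiri, \emph{Maximal subgroups of $\mathrm{SL}(n,\Z)$}, Transform. Groups 21 (2016), 1063--1078.

\bibitem{Haettel} T. Haettel, \emph{Group actions on injective spaces and Helly graphs}, lecture notes, 2023.

\bibitem{HH} T. Haettel and J. Huang, \emph{Lattices, Garside structures and weakly modular graphs}, J. Algebra 656 (2024), 226--258.

\bibitem{Hirai} H. Hirai, \emph{Uniform modular lattices and affine buildings}, Adv. Geom. 20 (2020), 375--390.

\bibitem{Holt} D. F. Holt, \emph{Garside groups have the falsification by fellow-traveller property}, Groups Geom. Dyn. 4 (2010), 777--784.

\bibitem{HuangOsajda} J. Huang and D. Osajda, \emph{Helly meets Garside and Artin}, Invent. Math. 225 (2021), 395--426.

\bibitem{HullOsin} M. Hull and D. Osin, \emph{Transitivity degrees of countable groups and acylindrical hyperbolicity}, Israel J. Math. 216 (2016), 307--353.

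\bibitem{Ivanov} N. V. Ivanov, \emph{Subgroups of Teichm\"uller modular groups}, Translations of Mathematical Monographs 115, Amer. Math. Soc., 1992.

\bibitem{Kechris} A. S. Kechris, \emph{Classical descriptive set theory}, Graduate Texts in Mathematics 156, Springer, 1995.

\bibitem{MS} G. A. Margulis and G. A. Soifer, \emph{Maximal subgroups of infinite index in finitely generated linear groups}, J. Algebra 69 (1981), 1--23.

\bibitem{OP} D. Osajda and P. Przytycki, \emph{Tits alternative for $2$-dimensional $\mathrm{CAT}(0)$ complexes}, Forum Math. Pi 10 (2022), e25.

\bibitem{Pervova} E. L. Pervova, \emph{Everywhere dense subgroups of one group of tree automorphisms}, Proc. Steklov Inst. Math. 231 (2000), 339--350.

\bibitem{Tits} J. Tits, \emph{Free subgroups in linear groups}, J. Algebra 20 (1972), 250--270.

\end{thebibliography}

\end{document}
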